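\documentclass{article}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Theorem}{Main Result}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\def\qed{{\hfill\hphantom{.}\nobreak\hfill$\Box$}\par\medskip}
\newcommand{\proof}{\noindent\emph{Proof.~}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\BT}{\mathcal{B}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\bd}{\partial_\infty}

\begin{document}

\title{Rigidity at infinity of arbitrary Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine exactly when an irreducible Euclidean building of dimension at least two can be recovered from its complete building at infinity. Leaving Euclidean cones aside, the only exceptions are the Bruhat--Tits buildings of simple algebraic groups over algebraically closed complete fields. No local finiteness, discreteness or Moufang condition is assumed. For $\R$-trees with a two-transitive action on the ends, we show that one branch point of finite valency already forces rigidity.
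\end{abstract}

\section{Introduction}

Every Euclidean building $X$, discrete or not, is bounded by a spherical building $\bd X$, and one may ask how much of $X$ this combinatorial object remembers. Euclidean cones have to be set aside, because $\bd X$ also bounds the cone over itself. In dimension one, where $X$ is a tree and $\bd X$ has no structure, the question needs a group action.

K. Struyve~\cite{Str} proved rigidity, for trees and for buildings, when both of the spaces being compared are locally finite. We weaken this hypothesis for trees and remove it for buildings. By a \emph{homothety} we mean a bijection multiplying all distances by a positive constant, its \emph{ratio}.

\begin{Theorem}\label{thm:1}
Let a group $G$ act isometrically on leafless trees $T_1$ and $T_2$, two-transitively on their ends, and let $f:\bd T_1\to\bd T_2$ be an equivariant bijection. Suppose that some branch point of $T_1$ has finite valency and that $T_2$ has at least two branch points. Then $f$ is induced by a unique homothety $T_1\to T_2$.
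\end{Theorem}

Our principal result concerns higher dimensions. Absolute values on fields are always non-trivial and non-archimedean. For a simple algebraic group $\GG$ over an algebraically closed field $K$, we write $\Delta(\GG,K)$ for its spherical building, and $\BT(\GG,K,|\cdot|)$ for its Bruhat--Tits building~\cite{BT} with respect to an absolute value.

\begin{Theorem}\label{thm:2}
Let $X_1$ and $X_2$ be irreducible Euclidean buildings of dimension at least two, neither of them a Euclidean cone, and let $f:\bd X_1\to\bd X_2$ be an isometry of their complete buildings at infinity. Then exactly one of the following holds.
\begin{itemize}
\item[(i)] The map $f$ is induced by a unique homothety $X_1\to X_2$.
\item[(ii)] There are an algebraically closed field $K$, a simple algebraic group $\GG$ over $K$, two inequivalent complete absolute values $|\cdot|_1$ and $|\cdot|_2$ on $K$, and homotheties $X_i\to\BT(\GG,K,|\cdot|_i)$ under which $f$ becomes the identity of $\Delta(\GG,K)$.
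\end{itemize}
\end{Theorem}

An algebraically closed valued field has an infinite residue field and a divisible value group. So (i) holds as soon as \emph{one} of the two buildings is locally finite, or is simplicial, or has a building at infinity which is not Moufang.

Conclusion (i) was obtained by B. Leeb~\cite{Lee} for maps which are continuous in the cone topology, by B. Kleiner and B. Leeb~\cite{KL} and by L. Kramer and R. Weiss~\cite{KW} for maps coming from quasi-isometries, and in~\cite{Str} for two locally finite buildings. For simplicial buildings with a Moufang building at infinity see~\cite[27.6]{Wei}. Kramer and Weiss conjectured it for all simplicial buildings (\cite[4.29]{KW}, see also~\cite{Kra}), and noted that the valuations of $\mathbb{C}$ give non-discrete counterexamples. Main Result~\ref{thm:2} contains the simplicial case and shows that all counterexamples are of the kind they noted.

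The model for our statement is the theorem of F. K. Schmidt~\cite{Sch}: a commutative field which is complete for two inequivalent absolute values is algebraically closed. Here no field is given in advance, and most of the work lies in producing one.

Finally, every building which appears in (ii) does fail to be rigid (Theorem~\ref{thm:3}), so the list of exceptions cannot be shortened. The example in the addendum of~\cite{Str} shows that the valency condition in Main Result~\ref{thm:1} cannot be omitted.

\section{Note about the proof}

The new ingredient is a principle of Liouville type (Proposition~\ref{prop:liouville}). If $f$ is not induced by a homothety, then each panel carries two topologies, and a map between panels which is continuous for both is constant unless its image is dense. We apply this to the coordinate changes of a generalized polygon, regarded as functions of the apartment on which the coordinates are based. These functions are bounded, hence constant, and this produces all root elations. A second application turns each panel into the projective line over a commutative field. Schmidt's theorem and the classification of Moufang buildings then finish the proof.

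The nested equations used for Proposition~\ref{prop:liouville} are inspired by Dudley's argument for automatic continuity~\cite{Dud}. The passage from buildings to panel trees by means of projectivities follows~\cite{Lee,KW,Str}.

\section{Trees and actions}

For the basic facts on trees recalled here we refer to~\cite{Chi}.

\subsection{Definitions}

A \emph{tree} $T$ is from now on a leafless $\R$-tree with at least three ends. It need not be metrically complete. We write $(a,b)$ for the line joining two ends, and $m(a,b,c)$ for the branch point determined by three ends.

The set of ends lying in a given direction at a given point is a \emph{shadow}. The shadows generate a topology on $\bd T$. For any base point $x$ it is induced by the ultrametric $d(a,b)=\exp(-\mathrm{dist}(x,(a,b)))$. This metric is complete: along a Cauchy sequence the rays from $x$ agree on longer and longer segments, whose union is a ray.

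A \emph{height function} at an end $a$ is a function $h:T\to\R$ which increases at unit speed along every ray towards $a$. It is unique up to an additive constant. The formula $\rho_h(b,c)=\exp h(m(a,b,c))$, with $\rho_h(b,b)=0$, defines a complete ultrametric on $\bd T\setminus\{a\}$ inducing the same topology. It determines $T$, since the lines $(a,b)$ cover $T$, and the points of heights $s$ on $(a,b)$ and $s'$ on $(a,c)$ are at distance
\begin{equation}\label{eq:dist}
2\max\{s,s',\log\rho_h(b,c)\}-s-s'.
\end{equation}

\subsection{Isometries of trees}

An isometry is \emph{elliptic} if it fixes a point, and \emph{hyperbolic} otherwise. A hyperbolic isometry fixes exactly two ends. Its positive powers converge to the attracting end, uniformly outside any neighborhood of the repelling end. The product of two elliptic isometries without a common fixed point is hyperbolic \cite[Lem.~III.2.2]{Chi}.

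If $g$ fixes $a$ and $h$ is a height function at $a$, then $h\circ g-h$ is a constant $\beta_a(g)$, and $\beta_a$ is a homomorphism. If $\beta_a(g)=0$, then $g$ fixes a ray towards $a$ pointwise. Otherwise $g$ is hyperbolic, and $a$ is attracting if and only if $\beta_a(g)>0$.

\begin{lemma}\label{lemma:abs}
Let $K$ be an infinite field and let $\PSL(K)$ act isometrically on a tree $T$ with at least two branch points, such that $\bd T=\PP(K)$ equivariantly. Let $h$ be the height function at $\infty$ with $\rho_h(0,1)=1$. Then $\rho_h(y,z)=|y-z|$ for a complete absolute value on $K$.
\end{lemma}
\proof
Put $|y|=\rho_h(0,y)$. Translations are commutators in the stabilizer of $\infty$, so they preserve $h$. Hence $\rho_h(y,z)=|y-z|$ and $|-y|=|y|$. For $y\neq0$ the map $z\mapsto-y^2/z$ swaps $0$ and $\infty$ and sends $y$ to $-y$. So it reflects the line $(0,\infty)$ in the point of height $\log|y|$, that is, $|y^2/z|=|y|^2/|z|$. It follows successively that $|1/z|=1/|z|$, that $|y^2z|=|y|^2|z|$, and that $|yz|^2=|y^2z^2|=|y|^2|z|^2$. The absolute value is non-trivial because there are two branch points.
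\qed

\subsection{Pairs of trees}

In this section $G$ acts isometrically on two trees $T_1$ and $T_2$, whose sets of ends are identified with the same two-transitive $G$-set $\Omega$. We write $d_i$ and $\beta^i_a$ for the objects defined by $T_i$, and speak of $i$-neighborhoods, $i$-continuity and so on. A map is \emph{doubly continuous} if it is both $1$-continuous and $2$-continuous.

The first lemma is a form of the familiar fact that translation lengths determine a tree (compare~\cite{CM}).

\begin{lemma}\label{lemma:prop}
Suppose that $\beta^2_a=\kappa\beta^1_a$ on $G_{a,b}$, for some ends $a\neq b$ and some $\kappa>0$. Then the identity of $\Omega$ is induced by a homothety $T_1\to T_2$ of ratio $\kappa$.
\end{lemma}
\proof
Rescale so that $\kappa=1$. By two-transitivity the hypothesis holds for all pairs of ends. An element of $G_a$ on which $\beta^1_a$ or $\beta^2_a$ is non-zero fixes a second end, so $\beta^1_a=\beta^2_a$ on all of $G_a$. Hence there is a bijection $h\mapsto\tilde h$ from the height functions of $T_1$ to those of $T_2$, which preserves the end and commutes with $G$ and with adding constants.

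If $h$ and $h'$ are height functions at distinct ends, then $h+h'$ has a constant value $\langle h,h'\rangle$ on the line joining these ends. The difference $\langle\tilde h,\tilde h'\rangle-\langle h,h'\rangle$ depends only on the two ends and is $G$-invariant, so it is constant. After adding the same number to every $\tilde h$, it is zero. For height functions $h,h',h''$ at distinct ends $a,b,c$ one has
\[
2\log\rho_h(b,c)=\langle h,h'\rangle+\langle h,h''\rangle-\langle h',h''\rangle .
\]
So $\rho_h=\rho_{\tilde h}$, and (\ref{eq:dist}) gives the isometry.
\qed

\begin{lemma}\label{lemma:hyp}
If $T_1$ has at least two branch points, then $\beta^1_a$ is non-zero on $G_{a,b}$. In particular $\Omega$ is infinite, and every line contains infinitely many branch points.
\end{lemma}
\proof
Otherwise Lemma~\ref{lemma:prop} shows that $T_1$ is isometric to the cone over $\Omega$.
\qed

We call $T_1$ and $T_2$ \emph{independent} if for all ends $a\neq b$ there is a $t\in G_{a,b}$ with $\beta^1_a(t)>0>\beta^2_a(t)$. Passing to $t^{-1}$ shows that this notion is symmetric.

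\begin{prop}\label{prop:dich}
If both trees have at least two branch points, then either the identity of $\Omega$ is induced by a unique homothety, or the trees are independent.
\end{prop}
\proof
By Lemma~\ref{lemma:hyp} the image of $(\beta^1_a,\beta^2_a):G_{a,b}\to\R^2$ lies in neither coordinate axis. So this subgroup either lies in a line of positive slope, and Lemma~\ref{lemma:prop} applies, or it meets the open quadrant $\R_{>0}\times\R_{<0}$. In the latter case the trees are independent by two-transitivity. A homothety is determined on the branch points by its action on ends, and hence everywhere by Lemma~\ref{lemma:hyp}.
\qed

\begin{prop}\label{prop:liouville}
Suppose that $T_1$ and $T_2$ are independent. Let $D\subset\Omega$ have finite complement and let $F:D\to\Omega$ be doubly continuous. Then $F$ is constant, or $F(D)$ is dense in both topologies.
\end{prop}
\proof
Suppose that $F(a)\neq F(b)$ and that some $w\in\Omega$ lies outside the $2$-closure of $F(D)$. By symmetry it suffices to refute this. Composing $F$ with an element of $G$ which sends $w$ to $a$ and $F(b)$ to $b$, we may assume that $F(b)=b\neq F(a)$ and that $F(D)$ misses a $2$-neighborhood of $a$. Choose a closed $d_1$-ball $N\subset D\setminus\{b\}$ around $a$, of positive radius, such that $F(N)$ misses a $1$-neighborhood of $b$.

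Take $t\in G_{a,b}$ with $\beta^1_a(t)>0>\beta^2_a(t)$. As $m\to\infty$, the maps $t^mF$ converge to $a$ uniformly on $N$ for $d_1$, and to $b$ uniformly on $D$ for $d_2$. They fix $b$, and for large $m$ they map $N$ into $N$ and $D$ into $D$. We can therefore choose such maps $F_k=t^{m_k}F$, for $k=1,2,\dots$, with
\[
\mathrm{diam}_1\,F_j\cdots F_k(N)\le 1/k\quad(1\le j\le k),\qquad
\mathrm{diam}_2\,F_1\cdots F_k(D)\le 1/k .
\]
Indeed, once $F_1,\dots,F_{k-1}$ are chosen, every large $m_k$ will do, because the maps $F_j\cdots F_{k-1}$ are $1$-continuous at $a$ and $2$-continuous at $b$.

For fixed $j$ the sets $F_j\cdots F_k(N)$ decrease with $k$. As $N$ is complete, the points $F_j\cdots F_k(a)$ have a $d_1$-limit $z_j\in N$. By $1$-continuity $z_j=F_j(z_{j+1})$. Hence $z_1$ belongs to $F_1\cdots F_k(D)$ for every $k$. So does $b$, whence $d_2(z_1,b)=0$. This contradicts $b\notin N$.
\qed

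\section{Euclidean buildings}

Our references for Euclidean buildings are~\cite{Par,Rou,Tit86}, and for spherical buildings~\cite{Tit74,TW,VM}.

\subsection{Definitions}

We keep the conventions of~\cite{Str}. Euclidean buildings need not be discrete or metrically complete, and they carry their maximal system of charts. We always pass to the thick reduction (\cite[Section~4.9]{KL}, \cite[4.12]{KW}). So if $X$ is irreducible, then $\bd X$ is a thick irreducible spherical building, and isometries between such boundaries correspond to isomorphisms of buildings, not necessarily type-preserving. To avoid confusion with the apartments of $\bd X$, those of $X$ will be called \emph{flats}. A panel is identified with its set of chambers.

A spherical building of rank two is a \emph{generalized $n$-gon}, that is, a bipartite graph $\Gamma$ of diameter $n$ and girth $2n$. Paths never backtrack. A path of length at most $n$ is a shortest path, and it is the only one if its length is less than $n$. A \emph{root} is a path of length $n$, and its ends are \emph{opposite}. A path of length $n+1$ lies in a unique \emph{apartment}, which is a cycle $(x_i)_{i\in\Z/2n}$. The panel at a vertex $v$ is identified with the set $\Gamma(v)$ of its neighbors.

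If $u$ and $v$ are at distance $n-1$, then $\pr(u,v)$ denotes the neighbor of $u$ on the shortest path to $v$. For opposite $u$ and $v$ we have the \emph{perspectivity} $[u,v]:\Gamma(u)\to\Gamma(v)$, $z\mapsto\pr(v,z)$. Compositions of perspectivities, read from right to left, are \emph{projectivities}.

Let $\Gamma$ be thick and $n\ge3$. The group $\Pi(v)$ of projectivities of $\Gamma(v)$ is two-transitive~\cite[1.2]{Kna}. The \emph{root group} of a root $(x_0,\dots,x_n)$ consists of the automorphisms fixing $\Gamma(x_1),\dots,\Gamma(x_{n-1})$ pointwise. It acts freely on $\Gamma(x_0)\setminus\{x_1\}$, and $\Gamma$ is \emph{Moufang} if this action is transitive for every root. In that case the groups induced on $\Gamma(v)$ by the roots starting at $v$ form the \emph{Moufang set} at $v$.

\subsection{Panel trees and projectivities}\label{sec:panel}

Let $X$ be irreducible of dimension at least two. We use the following standard facts.
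\begin{itemize}
\item[(B1)] Each panel $P$ of $\bd X$ is the set of ends of a \emph{panel tree} $X(P)$. The projection between two opposite panels is induced by an isometry of their trees (\cite[Prop.~4 and \S9]{Tit86}).
\item[(B2)] Each irreducible rank two residue $R$ of $\bd X$ is the building at infinity of a two-dimensional Euclidean building, whose panel trees are the $X(P)$ with $P\subset R$. This is the cross section of a parallel set, or the fa\c{c}ade, attached to $R$ (\cite[Section~4.8]{KL}, \cite{Rou}).
\item[(B3)] An isomorphism $\bd X\to\bd X'$ whose restriction to each panel is induced by an isometry of panel trees is induced by an isometry $X\to X'$ (\cite[Thm.~2]{Tit86}, \cite[4.28]{KW}).
\end{itemize}

In the rest of this section and in Section~\ref{sec:local}, $X$ has dimension two and $\Gamma=\bd X$ is a thick $n$-gon with $n\geq 3$. Then (B1) has the following explicit form. The points of the panel tree $X(v)$ are the rays of $X$ pointing to $v$, two rays being identified if they eventually coincide. Sending $o\in X$ to the ray $[o,v)$ gives a surjection $p_v:X\to X(v)$. If the boundary of a flat $A$ contains the path $(u,v,u')$, then $p_v$ identifies the space of lines in $A$ pointing to $v$ isometrically with the line $(u,u')$ of $X(v)$.

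For opposite $u$ and $v$, the lines from $u$ to $v$ form the \emph{wall tree}, which $p_u$ and $p_v$ map isometrically onto $X(u)$ and $X(v)$. Its lines correspond to the flats with $u$ and $v$ in their boundary. Using the same symbol for a projectivity and for the isometry of panel trees inducing it, we thus have
\begin{equation}\label{eq:persp}
[u,v](p_u(o))=p_v(o)\quad\text{for every point $o$ of such a flat.}
\end{equation}
Moreover, three roots from $u$ to $v$ span three flats, which meet pairwise in half-planes bounded by a common line.

Now let $(x_i)$ be an apartment, with flat $A$. Choose polar coordinates $(r,\vartheta)$ on $A$ such that $x_i$ is the direction $i\pi/n$, and consider the linear forms $\alpha_i=r\sin(\vartheta-i\pi/n)$. They satisfy
\[
\alpha_0+\alpha_2=\lambda\alpha_1,\qquad\text{where }\lambda=2\cos(\pi/n)>0.
\]
The form $\alpha_i$ gives an isometric coordinate on the line $(x_{i-1},x_{i+1})$ of $X(x_i)$, increasing towards $x_{i+1}$. For $z\in\Gamma(x_i)\setminus\{x_{i-1},x_{i+1}\}$ let $\varphi_i(z)$ be the coordinate of $m(x_{i-1},x_{i+1},z)$.

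For $e\in\Gamma(x_1)\setminus\{x_0,x_2\}$ the vertex $e^*=\pr(x_{n+1},e)$ is opposite both $x_0$ and $x_2$. Put
\[
\pi_e=[e^*,x_0]\,[x_2,e^*]:\Gamma(x_2)\to\Gamma(x_0),
\]
and let $M_e$ be the line $\{o\in A\mid p_{x_1}(o)=m(x_0,x_2,e)\}$. The identity in the next lemma is of a kind familiar from valuations of polygons (compare~\cite{SVM}).

\begin{lemma}\label{lemma:pi}
For $o\in M_e$ one has $\pi_e(p_{x_2}(o))=p_{x_0}(o)$. Consequently $\pi_e(x_1)=x_1$, $\pi_e(x_3)=x_{-1}$, and for all other $z\in\Gamma(x_2)$,
\begin{equation}\label{eq:phi}
\varphi_0(\pi_e z)=\lambda\varphi_1(e)-\varphi_2(z).
\end{equation}
\end{lemma}
\proof
Consider the roots from $x_1$ to $x_{n+1}$ through $x_0$, $x_2$ and $e$. The three flats they span contain $M_e$. One of them has $x_2$ and $e^*$ in its boundary, and another one $e^*$ and $x_0$. So the first claim follows by applying (\ref{eq:persp}) twice. As $\alpha_1=\varphi_1(e)$ on $M_e$, it says that $\pi_e$ sends the point of $(x_1,x_3)$ with coordinate $s$ to the point of $(x_{-1},x_1)$ with coordinate $\lambda\varphi_1(e)-s$.
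\qed

\subsection{Global and local structure}\label{sec:local}

The residue $\Gamma_o$ at a point $o\in X$ is a generalized $n$-gon, possibly not thick. With edges of length $\pi/n$ it is the space of directions at $o$. Taking the germ of $[o,v)$ defines a graph homomorphism $r_o:\Gamma\to\Gamma_o$, which is injective on the boundary of every flat through $o$.

For $z,z'\in\Gamma(v)$ one has
\begin{equation}\label{eq:germ}
r_oz=r_oz'\iff z\text{ and }z'\text{ lie in the same direction at }p_v(o).
\end{equation}
Indeed, the sectors from $o$ to the edges $\{v,z\}$ and $\{v,z'\}$ share the ray $[o,v)$, and by convexity each side of (\ref{eq:germ}) says that they also share an interior point.

Give the vertex set of $\Gamma$ the coarsest topology for which every $r_o$ is locally constant. By (\ref{eq:germ}) it induces on $\Gamma(v)$ the topology of $\bd X(v)$. For the locally finite case of the next lemma compare~\cite{GKVW}.

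\begin{lemma}\label{lemma:cont}
The map $\pr$ is continuous on the set of pairs at distance $n-1$.
\end{lemma}
\proof
Let $w=\pr(u,v)$ and $o\in X$. Choose a flat with $u$ and $v$, and hence $w$, in its boundary, and a point $q_0$ of this flat. Take $q$ so far along $[q_0,w)$ that $\angle_q(o,q_0)<\pi/2n$. Then $\angle_q(o,w)>\pi-\pi/2n$.

Let $u',v'$ be at distance $n-1$ with $r_qu'=r_qu$ and $r_qv'=r_qv$, and put $w'=\pr(u',v')$. It suffices to show that $r_ow'=r_ow$. The vertices $r_qu$ and $r_qv$ are at distance $n-1$, so uniqueness of the shortest path gives $r_qw'=r_qw$. The two angles of a triangle with one vertex at infinity have sum at most $\pi$ (apply~\cite[II.9.3]{BH} in the completion of $X$). Hence $\angle_o(q,w)$ and $\angle_o(q,w')$ are less than $\pi/2n$. So $\angle_o(w,w')<\pi/n$, which forces $r_ow=r_ow'$.
\qed

\subsection{Homotheties and Euclidean cones}

\begin{prop}\label{prop:one}
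Let $X_1$ and $X_2$ be irreducible of dimension at least two, with the same building at infinity $\Delta$. If the identity of some panel $P$ is induced by a homothety $X_1(P)\to X_2(P)$, then the identity of $\Delta$ is induced by a homothety $X_1\to X_2$.
\end{prop}
\proof
Rescale so that the given homothety is an isometry. Call a panel \emph{good} if its identity is induced by an isometry of the two panel trees. By (B3) it suffices to show that all panels are good. Two panels of the same type have a common opposite, so by (B1) goodness depends only on the type. By (B2) and irreducibility we are reduced to showing, in dimension two, that if $\Gamma(x_0)$ is good then so is $\Gamma(x_1)$.

Let $g\in\Pi(x_1)$ fix $x_0$ and $x_2$. By (\ref{eq:phi}) we have, in both buildings,
\[
\lambda\beta_{x_2}(g)=\lambda\varphi_1(ge)-\lambda\varphi_1(e)=\varphi_0(\pi_{ge}z)-\varphi_0(\pi_ez).
\]
The right-hand side is a signed distance between branch points of the tree at $x_0$, so it is the same for $X_1$ and $X_2$. Now apply Lemma~\ref{lemma:prop}.
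\qed

The first part of the next lemma is contained in~\cite[4.26]{KW}.

\begin{lemma}\label{lemma:cone}
Let $X$ be irreducible of dimension at least two and not a Euclidean cone. Then each panel tree has at least two branch points, and a homothety of $X$ acting trivially at infinity is the identity.
\end{lemma}
\proof
For the first claim, apply Proposition~\ref{prop:one} to $X$ and the cone over $\bd X$. A homothety acting trivially at infinity fixes the branch points of each panel tree. By Lemma~\ref{lemma:hyp} it has ratio one and acts trivially on these trees. On each flat it is therefore a translation preserving all walls, hence trivial.
\qed

\section{Proof of Main Result~\ref{thm:1}}

Identify the two sets of ends through $f$, and let $x\in T_1$ be a branch point of finite valency. By Lemma~\ref{lemma:hyp}, applied to $T_2$, there are infinitely many ends. So $x$ is not the only branch point of $T_1$. By Proposition~\ref{prop:dich} we may assume that the trees are independent, and we seek a contradiction.

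As in~\cite{KW,Str}, we first find an element $g\in G_x$ fixing no direction at $x$. Let $a,b,b'$ be ends with $m(a,b,b')=x$. Each hyperbolic element of $G_a$ is conjugate in $G_a$ to an element of $G_{a,b}$, so $\beta^1_a(G_a)=\beta^1_a(G_{a,b})$. Hence some element of the kernel of $\beta^1_a$ sends $b$ to $b'$, and it fixes $x$. Thus $G_x$ is transitive on the finite set of directions at $x$, and $g$ exists by orbit counting.

Choose $t\in G_{a,b}$ with $\beta^1_a(t)>0>\beta^2_a(t)$, and $k\in G_a$ with $kb\neq b$. The commutator $u=ktk^{-1}t^{-1}$ fixes $a$, moves $b$, and is elliptic on both trees. So in each tree its fixed points on $(a,b)$ form a ray towards $a$. Consider the corresponding rays for $u_j=t^{-j}ut^j$ as $j\to\infty$. In $T_1$ they exhaust $(a,b)$, so $u_j\in G_x$ for large $j$. In $T_2$ they form a strictly decreasing sequence $R_j$ with empty intersection.

There are arbitrarily large $j<l$ such that $w=u_j^{-1}u_l$ fixes $x$ and all directions at $x$. In $T_2$ the fixed points of $w$ on $R_j$ are exactly those of $R_l$. By convexity, the fixed set of $w$ projects onto $R_l$ under the nearest point projection to $(a,b)$.

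The element $g$ fixes no end. So it is elliptic on $T_2$, and the projection of its fixed set to $(a,b)$ is bounded. For large $l$ the fixed sets of $g$ and $w$ in $T_2$ are therefore disjoint. Then $gw$ is hyperbolic on $T_2$ and fixes an end. But $gw$ fixes $x$ and no direction at $x$. This contradiction proves Main Result~\ref{thm:1}.

\section{Proof of Main Result~\ref{thm:2}}

Identify the buildings at infinity through $f$ and call the result $\Delta$. The two alternatives exclude each other, since in (ii) the two topologies on a panel differ. Uniqueness in (i) follows from Lemma~\ref{lemma:cone}. So we assume that the identity of $\Delta$ is not induced by a homothety, and we prove (ii).

Let $\Gamma$ be an irreducible rank two residue of $\Delta$, a thick $n$-gon with $n\geq3$. Before Section~\ref{sec:end} we work only with $\Gamma$, and $X_1$, $X_2$ denote the two-dimensional buildings attached to it by (B2). By Proposition~\ref{prop:one}, Lemma~\ref{lemma:cone} and Proposition~\ref{prop:dich}, the trees $X_1(v)$ and $X_2(v)$ are independent for the group $\Pi(v)$, for every vertex $v$.

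\subsection{Doubly continuous maps}

The vertex set of $\Gamma$ now has two topologies. By Lemma~\ref{lemma:cont}, every vertex built from fixed and variable vertices by repeated use of $\pr$ is a doubly continuous function of the variables. We use this without further comment.

\begin{lemma}\label{lemma:liou}
Let $D\subset\Gamma(v)$ have finite complement and let $F:D\to\Gamma(w)$ be doubly continuous. Then $F$ is constant, or $F(D)$ is dense in $\Gamma(w)$ for both topologies.
\end{lemma}
\proof
If $v$ and $w$ have the same type, compose with a projectivity $\Gamma(w)\to\Gamma(v)$ and apply Proposition~\ref{prop:liouville}.

Let the types differ. Suppose that $F(a)\neq F(b)$ and that $F(D)$ misses an $i$-neighborhood of $u\in\Gamma(w)$. Choose an apartment with $(x_0,x_1,x_2)=(F(a),w,u)$, and a vertex $z\in\Gamma(x_2)\setminus\{x_1,x_3\}$. Define $B:\Gamma(w)\to\Gamma(x_0)$ by $B(x_0)=x_{-1}$, $B(x_2)=x_1$ and $B(e)=\pi_e(z)$ otherwise. By (\ref{eq:phi}), the map $B$ is doubly continuous also at $x_0$ and $x_2$, and $BF(D)$ misses an $i$-neighborhood of $x_1$. Since $BF(a)=x_{-1}\neq BF(b)$ and $x_0$ has the type of $v$, this contradicts the first case.
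\qed

\subsection{The Moufang condition}

Fix an apartment $(x_i)$ and a vertex $e_0\in\Gamma(x_1)\setminus\{x_0,x_2\}$. Write
\[
\infty=x_1,\qquad 0=x_{-1},\qquad K=\Gamma(x_0)\setminus\{\infty\}.
\]
For $y\in K$ let $(x^y_i)$ be the apartment with $x^y_i=x_i$ for $0\le i\le n$ and $x^y_{-1}=y$. Let $\pi^y:\Gamma(x_2)\to\Gamma(x_0)$ be the projectivity $\pi_{e_0}$ formed in this apartment, and put $\tau_y=\pi^y(\pi^0)^{-1}$. Then $\tau_y$ fixes $\infty$ and sends $0$ to $y$. Define projectivities $\sigma^y_i:\Gamma(x_i)\to\Gamma(x^y_i)$, for $i\in\Z/2n$, by
\begin{align*}
\sigma^y_0&=\tau_y,\qquad \sigma^y_i=\mathrm{id}\quad(1\le i\le n-1),\\
\sigma^y_{i+n}&=[x_i,x^y_{i+n}]\,\sigma^y_i\,[x_{i+n},x_i]\quad(0\le i\le n-1).
\end{align*}
They send $x_{i\pm1}$ to $x^y_{i\pm1}$, and they are trivial for $y=0$.

In either of the two buildings, let $A$ and $A^y$ be the flats of $(x_i)$ and $(x^y_i)$. They share a half-plane whose boundary at infinity is the root $(x_0,\dots,x_n)$. Let $\iota_y:A\to A^y$ be the isometry fixing this half-plane pointwise.

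\begin{lemma}\label{lemma:iota}
For all $o\in A$ and all $i$ one has $\sigma^y_i(p_{x_i}(o))=p_{x^y_i}(\iota_yo)$. In particular $\beta_\infty(\tau_y)=0$.
\end{lemma}
\proof
For $1\le i\le n-1$, the ray $[o,x_i)$ eventually lies in the common half-plane, so $p_{x_i}(o)=p_{x_i}(\iota_yo)$. This covers $i=1$ and $i=2$, as $n\ge3$. By the case $i=1$, the map $\iota_y$ carries the line $M_{e_0}$ of $A$ to the corresponding line of $A^y$. For $o\in M_{e_0}$, Lemma~\ref{lemma:pi} and the case $i=2$ give
\[
\tau_y(p_{x_0}(o))=\pi^y(p_{x_2}(o))=\pi^y(p_{x_2}(\iota_yo))=p_{x_0}(\iota_yo).
\]
Every line of $A$ pointing to $x_0$ meets $M_{e_0}$, so the case $i=0$ follows. The other cases follow from (\ref{eq:persp}). Finally, $\tau_y$ fixes the ray $p_{x_0}(A\cap A^y)$ pointwise when $y\neq0$.
\qed

We now attach coordinates to each $y$, in the manner of~\cite[Chapter~3]{VM}. Put $z_0=x_0$ and $z_1=x_1$. A \emph{positive path} is a path $(z_0,z_1,\dots,z_k)$ with $k\le n+1$, and a \emph{negative path} is a path $(z_1,z_0,z_{-1},\dots,z_{-k})$ with $k\le n$. For $1-n\le j\le n$ put $j'=j+1$ if $j\ge1$, and $j'=j-1$ if $j\le0$. So in both cases $z_{j'}$ is the successor of $z_j$.

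Let $z_j$ be an inner vertex of such a path. Going back from $z_j$ through the edge $\{x_0,x_1\}$, and continuing along the apartment $(x^y_i)$, we obtain a root from $z_j$ to $x^y_{j+n}$. So these two vertices are opposite, and their perspectivity sends the predecessor of $z_j$ to $x^y_{j'+n}$. We define the \emph{$y$-coordinate} of the path at $z_j$ by
\[
c_j=(\sigma^y_{j+n})^{-1}[z_j,x^y_{j+n}](z_{j'})\ \in\ C_j:=\Gamma(x_{j+n})\setminus\{x_{j'+n}\}.
\]
Given the path up to $z_j$, the possible successors correspond bijectively to the elements of $C_j$. Note that $C_j$ does not depend on $y$.

An apartment through $\{x_0,x_1\}$ is determined by its positive path of length $n+1$, and also by its negative path of that length. Passing from the $y$-coordinates of the former to those of the latter gives a bijection
\[
\Phi^y:C_1\times\dots\times C_n\to C_0\times C_{-1}\times\dots\times C_{1-n}.
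\]

\begin{lemma}\label{lemma:Phi}
The map $\Phi^y$ does not depend on $y$.
\end{lemma}
\proof
Fix $c_1,\dots,c_n$, and write $\Phi^y(c_1,\dots,c_n)=(c_0,\dots,c_{1-n})$. Each $c_j$ with $j\le0$ is obtained from $y$ and fixed vertices by repeated use of $\pr$. By Lemma~\ref{lemma:liou} it suffices to show that, as $y$ varies, it misses a $2$-neighborhood of $x_{j'+n}$.

We work in $X_2$. For $o\in A$ consider the condition
\[
(*_j)\qquad r_o(c_j)\neq r_o(x_{j'+n}).
\]
For $1\le j\le n$ it means, by (\ref{eq:germ}), that $\alpha_{j+n}(o)\ge\varphi_{j+n}(c_j)$. The forms $\alpha_{n+1},\dots,\alpha_{2n}$ are all positive in the direction $\pi/2n$. So we can fix a point $o$, independent of $y$, which satisfies $(*_1),\dots,(*_n)$. We will show that $(*_j)$ then holds for all $j\le0$ and all $y$, which proves the lemma.

Fix $y$ and put $r=r_{\iota_yo}$. Let $(z_j)$ be the apartment with the given $y$-coordinates. Suppose that $r$ maps its positive or negative path up to $z_j$ to a path. As $r$ is injective on $(x^y_i)$, the above root from $z_j$ to $x^y_{j+n}$ is then mapped to a root. Hence $r$ carries $[z_j,x^y_{j+n}]$ to a perspectivity of the residue. It follows that the image does not backtrack at $r(z_j)$ if and only if
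\[
r(\sigma^y_{j+n}c_j)\neq r(\sigma^y_{j+n}x_{j'+n}).
\]
By Lemma~\ref{lemma:iota} and (\ref{eq:germ}), this is equivalent to $(*_j)$.

By induction, $r$ maps $(z_0,\dots,z_{n+1})$ to a path. This path lies in an apartment of the residue, so its ends are at distance $n-1$. The remaining $n-1$ edges of the cycle $(z_j)$ must map to the unique shortest path between these ends. So $r$ is injective on the whole cycle. The same equivalence, applied along the negative path, now gives $(*_j)$ for $j\le0$.
\qed

\begin{prop}\label{prop:moufang}
The polygon $\Gamma$ is Moufang, and the root group of $(x_0,\dots,x_n)$ induces the group $\{\tau_y\mid y\in K\}$ on $\Gamma(x_0)$.
\end{prop}
\proof
Each vertex is the last vertex of a unique positive or negative path of length between $1$ and $n$. Let $\theta_y$ be the bijection sending the vertex with given $0$-coordinates to the vertex with the same $y$-coordinates. It preserves the set of edges of these paths. Every other edge joins a vertex with coordinates $(c_1,\dots,c_{n-1})$ to one with coordinates $(c_0,\dots,c_{2-n})$. Two such vertices are adjacent if and only if there are $c_n$ and $c_{1-n}$ with $\Phi^y(c_1,\dots,c_n)=(c_0,\dots,c_{1-n})$. By Lemma~\ref{lemma:Phi}, $\theta_y$ is therefore an automorphism.

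The $y$-coordinates of the paths inside $(x^y_i)$ do not depend on $y$, so $\theta_y(x_i)=x^y_i$. For $0\le i\le n-1$, the map $\theta_y$ acts on $\Gamma(x_i)$ as
\[
[x^y_{i+n},x_i]\,\sigma^y_{i+n}\,[x_i,x_{i+n}]=\sigma^y_i .
\]
So $\theta_y$ lies in the root group of $(x_0,\dots,x_n)$ and induces $\tau_y$ on $\Gamma(x_0)$. Since $\tau_y(0)=y$ and the root was arbitrary, the proposition follows.
\qed

\subsection{Construction of the field}

\begin{prop}\label{prop:field}
The set $K$ has the structure of an algebraically closed field such that $\tau_y(z)=y+z$ and $\Pi(x_0)=\PGL(K)$.
\end{prop}
\proof
By Proposition~\ref{prop:moufang}, the rule $y+z=\tau_y(z)$ makes $K$ a group with neutral element $0$, and this operation is continuous. Let $H$ be the stabilizer of $0$ and $\infty$ in $\Pi(x_0)$, and let $\mu\in\Pi(x_0)$ swap $0$ and $\infty$. For $e\in\Gamma(x_1)\setminus\{x_0,x_2\}$ put $k_e=\pi_e\pi_{e_0}^{-1}\in H$, formed in the apartment $(x_i)$. Let $H_0$ be the group generated by the $k_e$.

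For fixed $g\in H$ consider the three families
\[
\tau_{gy}^{-1}g\tau_yg^{-1},\qquad gk_eg^{-1}k_e^{-1},\qquad\mu k_e\mu^{-1}k_e,
\]
with parameter $y$ or $e$. Their members lie in $H$ and in the kernel of $\beta_\infty$, so they preserve $\varphi_0$. Evaluating a family at any $z\in K\setminus\{0\}$ thus gives a doubly continuous function of the parameter whose image is not dense. By Lemma~\ref{lemma:liou} the families are constant. Taking $y=0$ and $e=e_0$ shows that they are trivial. Hence $H$ acts by automorphisms of $(K,+)$, the group $H_0$ is central in $H$, and conjugation by $\mu$ inverts $H_0$.

For $z\in K\setminus\{0\}$, the map $e\mapsto k_e(z)$ is not constant, by (\ref{eq:phi}) and Lemma~\ref{lemma:hyp}. So by Lemma~\ref{lemma:liou} the orbit $H_0z$ is dense in $K$.

Choose an element $1\in K\setminus\{0\}$. Let $\rho$ be the complete metric on $K$ given by the height function of $X_1(x_0)$ at $\infty$ with $\rho(0,1)=1$. Each $g\in H$ multiplies $\rho$ by $\rho(0,g1)$. As $H_0$ is abelian, the rule $(k1)(k'1)=kk'1$ defines a commutative and associative product on the dense set $H_01$, with unit $1$. It satisfies
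\begin{equation}\label{eq:mult}
\rho(yz,y'z)=\rho(0,z)\,\rho(y,y').
\end{equation}
So it is uniformly continuous on bounded sets, and extends to a continuous product on $K$ with the same properties. By continuity $(k1)z=k(z)$ for all $k\in H_0$ and $z\in K$. Since $H_0$ acts additively, the product is distributive, again by continuity. Expanding $(1+1)(y+z)$ in two ways shows that addition is commutative.

Let $z\neq0$. By (\ref{eq:mult}) the set $Kz$ is complete, hence closed. It contains the dense set $H_0z$, so $Kz=K$. Thus $K$ is a commutative field.

For $g\in H$ and $z\in H_01$ we have $g(z)=g(1)z$ and $z\,\mu(z)=\mu(1)$. By continuity these identities hold for all $z\in K\setminus\{0\}$. The two-transitive group $\Pi(x_0)$ is generated by $H$, $\mu$ and the $\tau_y$. It follows that
\[
\PSL(K)\le\Pi(x_0)\le\PGL(K).
\]
Now Lemma~\ref{lemma:abs}, applied to $X_1(x_0)$ and $X_2(x_0)$, gives two complete absolute values on $K$. They are inequivalent, since otherwise (\ref{eq:dist}) would give a homothety inducing the identity on the ends. By Schmidt's theorem~\cite{Sch} the field $K$ is algebraically closed, and then $\PSL(K)=\PGL(K)$.
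\qed

\subsection{Identification of the polygon}

\begin{prop}\label{prop:polygon}
The polygon $\Gamma$ is the building of a simple algebraic group of type $A_2$, $B_2$ or $G_2$ over an algebraically closed field.
\end{prop}
\proof
By Propositions~\ref{prop:moufang} and~\ref{prop:field}, the Moufang set at each vertex $v$ is the projective line over an algebraically closed field $K_v$. We note three consequences.
\begin{itemize}
\item[(a)] Each root group is the additive group of a field.
\item[(b)] Two opposite root groups with boundary vertex $v$ generate a group which is three-transitive on $\Gamma(v)$. So the pointwise stabilizer of an apartment is transitive, by conjugation, on the non-trivial elements of each root group of this apartment.
\item[(c)] If the Moufang set at $v$ is also the projective line over a skew field $k$, then $k\cong K_v$. Indeed, an isomorphism of Moufang sets normalized to fix $0$, $1$ and $\infty$ is additive and preserves inverses. By Hua's theorem~\cite{Hua} such a map is an isomorphism or an anti-isomorphism.
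\end{itemize}
We now go through the classification of Moufang polygons \cite[Chapters 16 and 17]{TW}, according to which $n\in\{3,4,6,8\}$.

If $n=3$, the plane is Pappian because its projectivity group is sharply three-transitive. By (c) its field is algebraically closed.

If $n=8$, some root group contains elements of order four, contrary to (a).

If $n=6$, then $\Gamma$ is defined by an anisotropic cubic norm structure over a field $k$, and one of its Moufang sets is $\PP(k)$. By (c) the field $k$ is algebraically closed. So the cubic form has dimension one, and $\Gamma$ is the hexagon of $G_2(k)$.

If $n=4$, then $\Gamma$ is wide, indifferent, of involutory type or of quadratic form type~\cite[Chapter~21]{TW}. In a wide quadrangle, consecutive root groups $U_1,\dots,U_4$ can be labeled so that $1\neq C_{U_1}(U_3)\neq U_1$. This contradicts (b).

An indifferent quadrangle is defined by a field $k$ of characteristic two and additive subgroups $k^2\subset l_0\subset k_0\subset k$, where $k_0$ generates $k$ as a ring. One Moufang set is $k_0\cup\{\infty\}\subset\PP(k)$, with root groups inside $\PSL(k)$. The stabilizer of $0$ and $\infty$ in $\PSL(k)$ acts by multiplication by squares, so (b) gives $k_0\subset k^2$. Hence $l_0=k_0=k$, and $\Gamma$ is of quadratic form type.

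A quadrangle of involutory type is defined by an involutory set $(k,k_0,\sigma)$, and one Moufang set is $\PP(k)$. By (c), $k$ is an algebraically closed commutative field. Then $k_0$ is the fixed field of $\sigma$, and $\Gamma$ is of quadratic form type for the form $a\mapsto a^\sigma a$ over $k_0$.

Finally let $\Gamma$ be defined by an anisotropic quadratic form over a field $k$. One Moufang set is $\PP(k)$, so $k$ is algebraically closed. The form therefore has dimension one, and $\Gamma$ is the quadrangle of $\mathrm{SO}_5(k)$.
\qed

\subsection{Identification of the buildings}\label{sec:end}

We return to the original $X_1$, $X_2$ and $\Delta$.

\begin{lemma}\label{lemma:split}
The building $\Delta$ is isomorphic to $\Delta(\GG,K)$ for a simple algebraic group $\GG$ over an algebraically closed field $K$.
\end{lemma}
\proof
By Proposition~\ref{prop:polygon} we may assume that the rank is at least three. Then $\Delta$ is Moufang by a theorem of Tits (see~\cite[Chapter~40]{TW}), and the Moufang set on a panel is the same in all irreducible rank two residues containing it. So the fields which Proposition~\ref{prop:polygon} attaches to these residues are all isomorphic to one field $K$. The Coxeter diagram has no label $5$, so it underlies a Dynkin diagram. Orienting its multiple edge suitably, if there is one, we find a group $\GG$ such that the corresponding irreducible rank two residues of $\Delta$ and $\Delta(\GG,K)$ admit type-preserving isomorphisms.

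Fix chambers $c$ of $\Delta$ and $c'$ of $\Delta(\GG,K)$. For each edge of the diagram choose such an isomorphism between the residues at $c$ and $c'$, sending $c$ to $c'$. On a common panel two of these isomorphisms differ, by Hua's theorem, by an element of $\mathrm{P\Gamma L}_2(K)$ fixing $c'$. Such an element extends to a type-preserving automorphism of either polygon. As the diagram is a tree, we can adjust the isomorphisms one after another so that they agree on common panels.

The reducible rank two residues are products of panels. So we obtain a bijection, preserving the adjacency relations, from the union of the rank two residues at $c$ to the corresponding union at $c'$. By Tits' extension theorem~\cite[4.1.2]{Tit74} it extends to an isomorphism of buildings.
\qed

\begin{lemma}\label{lemma:BT}
Let $K$ be algebraically closed. Up to homotheties inducing the identity at infinity, the Euclidean buildings other than the cone whose complete building at infinity is $\Delta(\GG,K)$ are the $\BT(\GG,K,|\cdot|)$ with $|\cdot|$ complete.
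\end{lemma}
\proof
Up to scaling, the tree of $\BT(\GG,K,|\cdot|)$ at a panel $\PP(K)$ is the one given by (\ref{eq:dist}) for the metric $|y-z|$. If $K$ is complete, all its ends lie in $\PP(K)$. So in the complete building at infinity, every chamber adjacent to a chamber of $\Delta(\GG,K)$ belongs to $\Delta(\GG,K)$, and the two spherical buildings coincide.

Conversely let $\bd X=\Delta(\GG,K)$, with $X$ not a cone. In an irreducible rank two residue $\Gamma$, let $\theta$ belong to the root group of $(x_0,\dots,x_n)$. The conjugate $\theta\pi_e\theta^{-1}$ is a projectivity, and it equals $\theta\pi_e$ since $\theta$ is trivial on $\Gamma(x_2)$. So $\theta$ acts on $\Gamma(x_0)=\PP(K)$ as a projectivity. Hence $\PSL(K)$ acts isometrically on the tree of $X$ at this panel. By Lemmas~\ref{lemma:abs} and~\ref{lemma:cone} this is the tree of a complete absolute value on $K$. Proposition~\ref{prop:one} now gives the homothety.
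\qed

By Lemmas~\ref{lemma:split} and~\ref{lemma:BT} there are complete absolute values $|\cdot|_1$ and $|\cdot|_2$ on $K$ and homotheties $X_i\to\BT(\GG,K,|\cdot|_i)$ as in (ii). If these absolute values were equivalent, the identity of $\Delta$ would be induced by a homothety, contrary to our assumption. Main Result~\ref{thm:2} is proved.

\appendix
\section{Addendum}

We check that each of the exceptions in Main Result~\ref{thm:2} is a true one. The field-theoretic arguments are classical, see~\cite{Sch,Kel}.

\begin{thm}\label{thm:3}
Let $X$ be an irreducible Euclidean building of dimension at least two which is not a Euclidean cone. The following are equivalent.
\begin{itemize}
\item[(a)] Some automorphism of $\bd X$ is not induced by a homothety of $X$.
\item[(b)] Some Euclidean building which is neither a cone nor homothetic to $X$ has its complete building at infinity isomorphic to $\bd X$.
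\item[(c)] The building $X$ is homothetic to $\BT(\GG,K,|\cdot|)$, for a simple algebraic group $\GG$ over an algebraically closed complete field $K$.
\end{itemize}
\end{thm}
\proof
Both (a) and (b) imply (c) by Main Result~\ref{thm:2}. Assume (c). Let $O$ be the valuation ring of $K$ and let $0<|s|<1$. By completeness, expansion in powers of $s$ gives a bijection between $O$ and $(O/sO)^{\mathbb{N}}$. So the cardinality $\mathfrak{m}$ of $K$ satisfies $\mathfrak{m}^{\aleph_0}=\mathfrak{m}$.

In particular $sO$ is uncountable, and we may take $s$ transcendental over the prime field. Then some automorphism of $K$ sends $s$ to $s^{-1}$. The induced automorphism of $\Delta(\GG,K)$ is discontinuous on a panel, which proves (a).

The Hahn series fields $K((t^{\mathbb{Q}}))$ and $K((t^{\R}))$ are algebraically closed, and complete for their $t$-adic absolute values. Well-ordered subsets of $\R$ are countable, so both fields have cardinality $\mathfrak{m}$. By Steinitz' theorem they are isomorphic to $K$ as abstract fields. By Lemma~\ref{lemma:BT} the two corresponding Bruhat--Tits buildings have complete building at infinity $\Delta(\GG,K)$. In the second one every point of a panel tree is a branch point, while in the first one this fails. So at least one of them is not homothetic to $X$, which proves (b).
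\qed

\end{document}
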